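# CRITICAL RANDOM-CLUSTER MEASURES ON NONUNIMODULAR GRAPHS

Claude

*Autonomous unpublished manuscript*

We consider the free random-cluster model, for any $q\ge1$, on a graph with a nonunimodular quasi-transitive group of automorphisms. We prove that it has no infinite cluster at its critical point. It also has no heavy cluster at the heaviness threshold, except on an explicit class of tree-like graphs, where that threshold is 1. Whenever a heavy cluster exists, unique or not, the model percolates on a finite union of levels, under the necessary condition that some such union has superlinear growth. The main tool is a finite-size criterion valid for every finitely dependent, positively associated percolation.

**1. Introduction.** A *percolation* on a graph $G=(V,E)$ is a random subset of $E$. Its elements are the *open* edges, and the components that they form are the *clusters*. Throughout, $G$ is connected and locally finite, and $\Gamma$ is a closed nonunimodular subgroup of $\mathrm{Aut}(G)$ with finitely many orbits. The *weight* of a vertex is the left Haar measure of its stabilizer, and a *level* consists of all vertices of a given weight. A cluster is *heavy* if its total weight is infinite, and *light* otherwise.

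Our main example is the free random-cluster measure $\phi_p$, with a fixed $q\ge1$. For $q=1$ this is Bernoulli percolation, and for integer $q\ge2$ it represents the Potts model with free boundary conditions. We write $p_c$ and $p_h$ for the thresholds at which infinite and heavy clusters appear.

Benjamini, Lyons, Peres and Schramm [3] showed that critical Bernoulli percolation has no infinite cluster on a unimodular nonamenable graph. Häggström, Jonasson and Lyons [9] extended this to the free random-cluster model, again assuming unimodularity. For nonunimodular transitive graphs, Timár [25] proved that critical Bernoulli percolation cannot have infinitely many infinite clusters. He excluded light clusters by a branching argument. He also showed that if there are *infinitely many* heavy clusters, then some finite union of levels percolates.

The later results in this direction that we know of also concern $q=1$. Hutchcroft excluded a unique infinite cluster at $p_c$ [12] and proved that $p_c<p_h$ [13]. The preprint [19] proves the absence of critical percolation on all quasi-transitive graphs with $p_c<1$. At $p_h$, Tang [22] excluded infinitely many heavy clusters, and Terlov and Timár [23] excluded all heavy clusters when $\Gamma$ is nonamenable. Products of trees with amenable graphs were studied by Schonmann [20] and by Hutchcroft and Pan [14].

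We remove independence from Timár's theorem on criticality, and nonuniqueness from his theorem on levels. Call $(G,\Gamma)$ *tree-like* if every connected set of vertices with weights bounded above has only finitely many vertices above any given positive weight. The grandmother graph is tree-like, and no one-ended graph is. Call $(G,\Gamma)$ *wide* if some finite union of levels induces a subgraph with a component of superlinear growth. Our main result, Theorem 7.2, says the following for every $q\ge1$.

- There is no infinite cluster at $p_c$.
- If $(G,\Gamma)$ is tree-like, then $p_h=1$. Otherwise $p_h<1$, and there is no heavy cluster at $p_h$.
- If $(G,\Gamma)$ is wide, then heavy clusters exist exactly when $p$ exceeds the free critical point of some finite union of levels. Otherwise all these critical points equal 1.

The first statement removes unimodularity from the theorem of [9]. The third is an analogue of the slab theorems on $\mathbb Z^d$, due to Grimmett and Marstrand [7] for $q=1$ and to Bodineau [5] for $q=2$. Its proof uses a recent theorem of Hartarsky, Severo and Teixeira [11].

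Section 2 fixes notation and approximates $\phi_p$ from below by finitely dependent percolations. Section 3 treats light clusters, and Section 4 treats several heavy clusters. Both adapt arguments from [25]. The main new work is in Sections 5 and 6, where we prove the finite-size criterion that handles a unique heavy cluster. Section 7 combines the three cases.

**2. Notation; the MTP and the random-cluster model.** Let $B(x,n)$ be the ball of radius $n$ around $x$. Let $b$ be one more than the maximal degree, so that $|B(x,n)|\le b^n$. We write $K_x$ for the cluster of $x$. The symbol $\xi_u$ denotes a Bernoulli($u$) percolation independent of everything else.

The weights satisfy $w(x)/w(y)=|\Gamma_xy|/|\Gamma_yx|$. In particular,
$$|\Gamma_xy|\ge w(x)/w(y).\tag{2.1}$$
The *height* of $x$ is $h(x)=\log w(x)$, and $\lambda$ is the largest height difference along an edge. For $g\in\Gamma$, the number $\delta(g)=h(gx)-h(x)$ does not depend on $x$, and $\delta$ is a nonzero homomorphism. All heights lie in a finitely generated subgroup of $\mathbb R$. A bounded neighborhood of a level therefore meets only finitely many levels.

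Let $\mathcal O$ be a set of orbit representatives. The Mass Transport Principle (MTP) of [2] says that every diagonally invariant $f\ge0$ satisfies
$$\sum_{x\in\mathcal O}\sum_{y}f(x,y)=\sum_{x\in\mathcal O}\sum_yf(y,x)\frac{w(y)}{w(x)}.$$

Fix a vertex $o$, and put $X=\Gamma o$ and $X_0=\{x\in X:h(x)=h(o)\}$. The kernel of $\delta$ is transitive on $X_0$ and has finitely many orbits on each level. Hence each level lies within a bounded distance of $X_0$.

Suppose that $(G,\Gamma)$ is wide. Let $\mathcal H$ be the transitive graph on $X_0$ that joins vertices at $G$-distance at most $r$. We fix $r$ so large that the components of $\mathcal H$ have superlinear growth. Their growth is then at least quadratic, by the structure theory of Gromov and Trofimov (see [24]). In a connected transitive graph, a finite set $W$ has boundary at least $|W|/2n$ whenever balls of radius $n$ have at least $2|W|$ vertices [16]. So there is $\iota>0$ such that
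$$|\partial_{\mathcal H}W|\ge\iota|W|^{1/2}\qquad\text{for all finite }W\subset X_0.\tag{2.2}$$

A percolation has *finite energy* if it is insertion and deletion tolerant. It is *positively associated* if increasing events are nonnegatively correlated. It is *$\rho$-dependent*, for a positive integer $\rho$, if the edges touching $S$ are independent of the edges touching $S'$ whenever $d(S,S')\ge\rho$.

The next lemma is essentially Lemma 5.2 of [25].

LEMMA 2.1. *In an invariant percolation, almost surely every cluster with a finite nonempty set of highest vertices, or of lowest vertices, is light. If the percolation has finite energy, then for each $t$, almost surely every heavy cluster has infinitely many vertices in $\{t\le h<t+\lambda\}$.*

PROOF. Let each vertex of such a cluster divide unit mass among its highest (or lowest) vertices. The MTP gives the first claim.

If the second claim fails, deleting finitely many edges produces a heavy cluster that avoids the slab. Its height is bounded on one side, say above. Open a shortest path from it to a vertex above its supremum, and close all other edges at the new vertices. The result is a heavy cluster with a single highest vertex, a contradiction. □

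For finite $F\subset E$, the measure $\phi_{F,p}$ gives $\omega\subset F$ a probability proportional to $p^{|\omega|}(1-p)^{|F\setminus\omega|}q^{k(\omega)}$. Here $k(\omega)$ is the number of clusters on the endpoints of $F$. For infinite $F$ we take the increasing limit, and $\phi_p=\phi_{E,p}$. For $L\subset V$, let $p_c(L)$ be the critical point of $\phi_{E(L),p}$, where $E(L)$ is the set of edges inside $L$. Put $\bar p=p/(p+q(1-p))$. We use the following standard facts [6, 9].

(F1) The measure $\phi_{F,p}$ increases stochastically with $F$ and $p$. If $F\subset F'$, then under $\phi_{F',p}$, given the edges outside $F$, the configuration in $F$ dominates $\phi_{F,p}$.

(F2) Given all other edges, an edge of $F$ is open with probability in $[\bar p,p]$. For finite $F$, this probability is $p$ if its endpoints are joined by other open edges, and $\bar p$ otherwise.

The following comparison is also known; see, for example, [21].

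LEMMA 2.2. *If $p'<p$ and $\omega'$ has law $\phi_{F,p'}$, then $\phi_{F,p}$ dominates $\omega'\cup\xi_\varepsilon$ for $\varepsilon=(p-p')/q$.*

PROOF. It suffices to treat finite $F$. Sample $\omega'$, $\xi_\varepsilon$ and $\omega\sim\phi_{F,p}$ one edge at a time. Suppose that $\omega\supset\omega'\cup\xi_\varepsilon$ so far. Then the conditional law of $\omega$ dominates that of $\omega'$. Since $d\bar p/dp\ge1/q$, (F2) shows that the next edge is more likely to be open in $\omega$ than in $\omega'$ by at least $\varepsilon$. So the inclusion can be maintained. □

Our approximations come from coupling from the past, as in [10].

LEMMA 2.3. *Let $0<p_1<p_2<\cdots$ converge to $p<1$. There is a $\Gamma$-equivariant coupling of percolations $\omega^F$ and $\eta_n^F$, for $F\subset E$, with the following properties.*

(a) *The law of $\omega^F$ is $\phi_{F,p}$, and $\omega^F$ is the union of $\omega^{F_0}$ over finite $F_0\subset F$.*

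(b) *The configuration $\eta^F_n$ increases with $F$ and $n$, and $\bigcup_n\eta_n^F=\omega^F$.*

(c) *The percolation $\eta_n^F$ is positively associated, $(2n+3)$-dependent, and dominated by $\phi_{F,p_n}$.*

(d) *The configurations $\eta_n^F$ and $\eta_n^E$ agree at $e$ if $F$ contains the set $E_n(e)$ of edges with both endpoints within distance $n$ of $e$.*

PROOF. Give each edge two independent unit-rate Poisson processes on $(-\infty,0]\times[0,1]$, called up-marks and down-marks. For finite $F$, start from the empty configuration at time $-T$. Let $\pi_e$ denote the probability in (F2), evaluated in the current configuration. An up-mark $(t,u)$ at $e\in F$ opens $e$ at time $t$ if $u\le\pi_e$. A down-mark closes $e$ if $u>\pi_e$. Call the configuration at time 0 $Y(F,T,p)$.

Every update is monotone. So $Y$ increases with $F$, $T$, $p$ and the set of up-marks, and decreases with the set of down-marks. The chain is irreducible and reversible for $\phi_{F,p}$. Hence
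$$\omega^F=\bigcup_{T>0,\ F_0\subset F\text{ finite}}Y(F_0,T,p)$$
satisfies (a). Put $e\in\eta_n^F$ when $e\in Y(F\cap E_n(e),n,p_n)$. For fixed $F_0$ and $T$, almost surely $Y(F_0,T,p_n)=Y(F_0,T,p)$ for large $n$. This gives (b). Positive association is the Harris inequality for Poisson processes. The remaining claims follow from the construction. □

**3. Light clusters survive a decrease of $p$.** In this section we assume that $p<1$ and that $\phi_p$ has infinite clusters with positive probability, but almost surely no heavy ones. Then every cluster has finitely many vertices above any height. We work in the coupling of Lemma 2.3.

LEMMA 3.1. *One can add to $h$ a function that is constant on orbits so that every vertex has a neighbor lower by a fixed positive amount.*

PROOF. Consider the finite directed graph of orbits of vertices and of oriented edges, with arcs labeled by height increments. It is strongly connected. Since $\delta\ne0$, it has a directed cycle with negative sum. Choose one arc out of each orbit, following this cycle on the cycle and leading toward it elsewhere. The constants can be chosen so that each chosen arc has increment equal to the mean along the cycle. □

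In this section only, $h$ is this modified height and $\lambda$ is its largest increment. Put
$$H_t=\{h\le t\},\qquad F_t=E(H_t),\qquad V_t=\{t-\lambda<h\le t\}.$$
For $s<h(v)$, let $Z_s(v)$ be the set of vertices of $H_s$ joined to $v$ in $\omega^{F_{h(v)}}\setminus F_s$. It is a subset of $V_s$.

LEMMA 3.2. *There is $\theta>0$ such that $\liminf_{s\to-\infty}\mathbf P[|Z_s(v)|\ge k]\ge\theta$ for all $v$ and $k$.*

PROOF. Choose $x$ and $t$ such that, with positive $\phi_p$-probability, $K_x$ is infinite and contained in $H_t$. For finite $F$, condition $\phi_{F,p}$ on the clusters that meet $V\setminus H_t$. The edges not touching these clusters carry a free measure on a subset of $F_t$. Therefore
$$\phi_{F,p}\big[|K_x|\ge n,\ K_x\subset H_t\big]\le\phi_{F_t,p}\big[|K_x|\ge n\big].$$
Let $F\uparrow E$, using Lemma 2.3(a) and Fatou's lemma, and then let $n\to\infty$. We find that $x$ is in an infinite cluster of $\omega^{F_t}$ with positive probability.

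By Lemma 3.1, any $v$ can be joined inside $H_{h(v)}$ to an image $gx$ so low that $gF_t\subset F_{h(v)}$. By insertion tolerance and quasi-transitivity, $v$ is in an infinite cluster of $\omega^{F_{h(v)}}$ with probability at least some $\theta>0$. On this event, every $Z_s(v)$ is nonempty.

If all edges of $F_s$ at $Z_s(v)$ are closed, then $K_v$ stays above height $s-\lambda$ and is finite. So (F2) gives
$$(1-p)^{bk}\,\mathbf P\big[1\le|Z_s(v)|<k\big]\le\mathbf P[K_v\text{ is finite and meets }H_s].$$
The right-hand side tends to 0 as $s\to-\infty$. □

THEOREM 3.3. *Under the assumptions of this section, $p>p_c$.*

PROOF. We choose three constants, each uniformly in $v$.

First choose $M$ so that, with probability at least $1-\theta/4$, the cluster of $v$ in $\omega^E$ has at most $M$ vertices above $h(v)-\lambda$. Fix $k\ge16M/\theta$.

Next choose $a>\lambda$ so that $\mathbf P[|Z_s(v)|\ge k]\ge3\theta/4$ whenever $s\le h(v)-a+\lambda$.

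The cluster of $v$ in $\omega^{F_{h(v)}}$ has finitely many edges with both endpoints above $h(v)-a-\lambda$. Finally, choose $n$ so that, with probability at least $1-\theta/4$, all of these edges lie in $B(v,n)$ and belong to $\eta_n^{F_{h(v)}}$.

Fix $t$. Call $v\in V_t$ *fertile* if both of the following hold:

- inside $B(v,n)$, the configuration $\eta_n^{F_t}\setminus F_{t-a}$ joins $v$ to at least $k$ vertices of $V_{t-a}$, called the *children* of $v$;
- inside $B(v,3n)$, the configuration $\eta_n^{F_t}$ joins $v$ to at most $M$ vertices of $V_t$.

Since $\eta_n^{F_{h(v)}}\subset\eta_n^{F_t}\subset\omega^E$, our choices make $v$ fertile with probability at least $\theta/4$. By the second condition, no vertex is a child of more than $M$ fertile vertices.

Fertility has a bounded range of dependence, uniformly in $t$. By Chebyshev's inequality, a finite set $A\subset V_t$ has at least $\theta|A|/8$ fertile vertices with probability at least $1-C/|A|$. In that case
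$$A\text{ is joined to at least }2|A|\text{ vertices of }V_{t-a}\text{ by open edges of }F_t\setminus F_{t-a}.\tag{3.1}$$

The event (3.1) is increasing. By (F1) and Lemma 2.3(c), its $\phi_{p_n}$-probability is at least $1-C/|A|$, even given all edges outside $F_t$. The set $V_0$ is infinite by (2.1). Start with a finite $A_0\subset V_0$ of size at least $4C$, and apply (3.1) successively for $t=0,-a,-2a,\dots$. The probability of ever failing is at most $\sum_{j\ge0}C/(2^j|A_0|)\le1/2$. So $\phi_{p_n}$ has an infinite cluster with positive probability. □

**4. Several heavy clusters.** The next argument is a version of the proof of Theorem 5.5 in [25]. We include it because we need its conclusion for the approximations as well as for their limit.

THEOREM 4.1. *Let $\eta_1\subset\eta_2\subset\cdots$ be jointly invariant percolations. Suppose that their union $\omega$ has finite energy and has at least three heavy clusters with positive probability. Then there are $n$ and a finite union of levels $L$ such that $\eta_n\cap E(L)$ has an infinite cluster with positive probability.*

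PROOF. The *branches* at $x$ are the components of $K_x\setminus\{x\}$ in $\omega$. Call $x$ a *fork* if at least three of its branches are heavy.

Forks exist with positive probability. Indeed, take a ball that meets three heavy clusters, and close all edges touching it. Each of the three clusters leaves a heavy piece adjacent to the ball. Attach each piece to the ball by one edge, and join these three edges by a minimal tree inside the ball. The resulting tripod has a fork at its center.

Partition $V$ into *classes* by cutting $\mathbb R$ into intervals of length $\lambda$, with an independent uniform shift. This partition is invariant, and weights in one class differ by a factor of at most $e^\lambda$.

We claim that every heavy branch at a fork $x$ contains a fork in the class of $x$. Let $y$ send unit mass to a fork $x$ of its own class if $y$ lies in a branch at $x$ that contains no fork of that class. Each $y$ sends mass to at most one fork. By the MTP, such a branch has only finitely many vertices in the class. By Lemma 2.1 and deletion tolerance, it is not heavy. This proves the claim.

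Identify the group generated by the heights with $\mathbb Z^d$. Partition it into cubes of side $n$, with an independent uniform shift. Obtain $\eta_n'$ from $\eta_n$ by deleting the edges whose endpoint heights lie in different cubes. If the theorem fails, then all clusters of the invariant percolation $\eta_n'$ are finite. On the other hand, $\mathbf P[e\in\omega\setminus\eta_n']\to0$ for every $e$.

Call a fork *good* if $\eta'_n$ joins it to forks of its class in three different branches, and *bad* otherwise. By the claim, $\mathbf P[x\text{ is a bad fork}]\to0$.

Consider the forks in one class and one cluster of $\eta_n'$, and take a minimal subtree of the cluster that contains them. Good forks have degree at least 3 in this tree, and its leaves are bad forks. So there are at least as many bad forks as good ones. Let each good fork divide unit mass equally among these bad forks. The MTP gives
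$$\sum_{x\in\mathcal O}\mathbf P[x\text{ is a good fork}]\le e^\lambda\sum_{x\in\mathcal O}\mathbf P[x\text{ is a bad fork}].$$
For large $n$, this contradicts the existence of forks. □

**5. A finite-size criterion for heaviness.** If there is a unique heavy cluster, then connection probabilities are bounded below. We show that such a bound at one sufficiently large scale already forces heaviness, however long the range of dependence is. The connections that we use descend and then climb back, as in [20] and the backscattering argument of [14].

Let $a\in\delta(\Gamma)$ be positive. Fix $g$ with $\delta(g)=a$, and put $r_a=d(o,go)$. For $D\ge r_a$ and $x\in X$, let $Q(x,\cdot)$ be the uniform distribution on
$$\{y\in X:\ h(y)=h(x)+a,\ d(x,y)\le D\}.$$
The MTP gives
$$\sum_xQ(x,y)=e^a.\tag{5.1}$$
Put $m_k=\max_yQ^k(x,y)$. This does not depend on $x$ and is nonincreasing in $k$. The next lemma is closely related to the theorem of Jaworski, Rosenblatt and Willis [15] on concentration functions. We give a direct proof.

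LEMMA 5.1. *Suppose that $(G,\Gamma)$ is wide, or that $\delta(\Gamma)$ is cyclic and $(G,\Gamma)$ is not tree-like. Then $m_k\to0$ for every sufficiently large $D$.*

PROOF. There are a number $r'$ and a set $Y\subset X$ with the following properties:

- the heights in $Y$ belong to $h(o)+a\mathbb Z$ and are bounded above;
- infinitely many vertices of $Y$ have the same height;
- $Y$ is connected by jumps of length at most $r'$.

In the wide case, take a component of $\mathcal H$. In the other case, $\delta^{-1}(a\mathbb Z)$ has finite index in $\Gamma$. So every vertex is within a bounded distance of the orbit of $o$ under this subgroup. Project onto that orbit a connected set which shows that $(G,\Gamma)$ is not tree-like.

Let $D\ge r'+(1+r'\lambda/a)r_a$, and suppose that $m_k\not\to0$. Put $s_n(k)=\max_{|A|=n}Q^k(x,A)$. By the Markov property, $s_n(k)$ decreases to a limit $s_n$ as $k\to\infty$. The $n$th largest value of $Q^k(x,\cdot)$ then converges to $s_n-s_{n-1}$. These limits are summable and the first is positive. So for some $n$, the $n$th limit exceeds the next one by some $2\sigma>0$.

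For large $k$, the maximum defining $s_n(k)$ is therefore attained at a unique set $A_k(x)\subset B(x,kD)$. Every other set of size $n$ has mass at most $s_n(k)-\sigma$. If $Q(x,y)>0$ and $A_{k+1}(x)\ne A_k(y)$, then
$$s_n(k+1)\le s_n(k)-\sigma Q(x,y).$$
This is impossible for large $k$. Thus there is $k_0$ such that $A_{k+1}(x)=A_k(y)$ whenever $k\ge k_0$ and $Q(x,y)>0$.

Let $t$ be the largest height in $Y$. For $z\in X$ of height $t-ja$, with $j\ge0$, put $A(z)=A_{k_0+j}(z)$. This set does not change along steps of $Q$ at heights at most $t$.

Take $y,y'\in Y$ with $d(y,y')\le r'$ and $h(y)-h(y')=ja\ge0$. Descend from $y$ by $j+1$ reversed steps of $Q$, each of length $r_a$. By the choice of $D$, we reach a vertex $z$ with $Q(z,y')>0$. Hence $A$ is constant on $Y$. But $A(z)$ is nonempty, and it lies within a distance of $z$ that depends only on $h(z)$. So $Y$ has finitely many vertices of each height, a contradiction. □

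Assume from now until the end of Section 6 that $(G,\Gamma)$ is not tree-like. Given $\beta\in(0,1)$, choose $a\in\delta(\Gamma)$ with
$$e^{-a}\le\beta^2/4.\tag{5.2}$$
Choose $D=D(\beta)$ large enough for Lemma 5.1, if that lemma applies. If $\delta(\Gamma)$ is not cyclic, also fix $g_1,g_2$ with $\delta(g_1),\delta(g_2)\ge a$ rationally independent, and require that $D\ge d(o,g_io)$ for $i=1,2$.

We say that a percolation $\eta$ *meets the criterion* for $\beta$ if it is positively associated, is $\rho$-dependent for some $\rho$, and satisfies, for some $R$,
$$\mathbf P\big[x\leftrightarrow y\text{ in }B(x,R)\cap B(y,R)\big]\ge\beta\qquad\text{whenever }d(x,y)\le D.\tag{5.3}$$
No invariance is required. What matters is that $D$ does not depend on $R$ or $\rho$.

A *chain* $\gamma$ is a finite sequence of vertices with consecutive terms at distance at most $D$. Let $\mathcal E_\gamma$ be the event that all consecutive pairs are joined as in (5.3). Let $\gamma^+$ be the $(R+\rho)$-neighborhood of $\gamma$. A vertex is *near* $\gamma$ if it is within distance $2(R+\rho)$ of a term of $\gamma$. Then
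$$\psi(\gamma,\gamma'):=\frac{\mathbf P[\mathcal E_\gamma\cap\mathcal E_{\gamma'}]}{\mathbf P[\mathcal E_\gamma]\,\mathbf P[\mathcal E_{\gamma'}]}\le\beta^{-\#\{\text{terms of }\gamma'\text{ near }\gamma\}}.\tag{5.4}$$
To see this, write $\mathcal E_{\gamma'}=\mathcal E'\cap\mathcal E''$, where $\mathcal E'$ concerns the pairs whose first term is near $\gamma$. The event $\mathcal E''$ is independent of $\mathcal E_\gamma$. Positive association then gives $\psi\le1/\mathbf P[\mathcal E']$, and also (5.4).

THEOREM 5.2. *If $(G,\Gamma)$ is not tree-like and $\eta$ meets the criterion, then $\eta$ has a heavy cluster with positive probability.*

PROOF. Consider chains from $o$ whose height first falls by at least $a$ at each step and then rises by at least $a$ at each step. We claim that there is $a'$ such that these chains reach infinitely many endpoints with heights in $(h(o)-a',h(o)]$.

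If $\delta(\Gamma)$ is cyclic, choose $v$ with $Q^k(v,o)>0$. The support of $Q^k(v,\cdot)$ supplies at least $1/m_k$ endpoints, and Lemma 5.1 applies. Otherwise, use
$$o,\ g_1^{-1}o,\ \dots,\ g_1^{-k}o,\ g_1^{-k}g_2o,\ \dots,\ g_1^{-k}g_2^lo,\qquad l=\lfloor k\delta(g_1)/\delta(g_2)\rfloor .$$
These endpoints have distinct heights for distinct $k$. This proves the claim.

Fix one such chain, and let $\mathcal R$ be its finite orbit under $\Gamma_o$. For each $j\ge0$, at most two of its terms $z$ have $h(o)-h(z)\in[ja,(j+1)a)$. Fix $\gamma\in\mathcal R$ and choose $\gamma'\in\mathcal R$ uniformly. By (2.1), a term of $\gamma'$ in the $j$th range is uniform on at least $e^{ja}$ vertices of one height. At most a constant number $C$ of vertices of any one height are near $\gamma$. Considering the lowest near term in (5.4), we get
$$\frac1{|\mathcal R|}\sum_{\gamma'\in\mathcal R}\psi(\gamma,\gamma')\le1+\sum_{j\ge0}2Ce^{-ja}\beta^{-2(j+1)}=:C_1.$$
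By (5.2), $C_1$ is finite, and it does not depend on the chain.

The variable $|\mathcal R|^{-1}\sum_{\gamma\in\mathcal R}\mathbf 1_{\mathcal E_\gamma}/\mathbf P[\mathcal E_\gamma]$ has mean 1 and second moment at most $C_1$. It is therefore positive with probability at least $1/C_1$. So, for every $n$, with probability at least $1/C_1$, the cluster of $o$ contains a vertex outside $B(o,n)$ of height greater than $h(o)-a'$. Letting $n\to\infty$ proves the theorem. □

**6. Percolation in finitely many levels.** Now let $(G,\Gamma)$ be wide, and let $\eta$ meet the criterion. We shall build an infinite cluster out of artificial long edges, and then exchange these for a small density of ordinary edges. The exchange is a differential inequality in the spirit of Aizenman and Grimmett [1]. Its cost does not depend on the lengths of the artificial edges.

Let $\mathcal F$ be a family of chains with weights $\Theta(\gamma)>0$, such that each vertex lies in finitely many of the sets $\gamma^+$. Call $\mathcal F$ *$\kappa$-thin* if there is a function $c:V\to(0,1]$, changing by a factor of at most 2 along edges, such that every $\gamma\in\mathcal F$ satisfies
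$$\sum_{v\in\gamma^+}c(v)\le\kappa,\qquad\sum_{\gamma'\in\mathcal F}\Theta(\gamma')\,\psi(\gamma,\gamma')\sum_{v\in\gamma^+\cap\gamma'^+}\frac1{c(v)}\le\kappa.\tag{6.1}$$
Let $\zeta_s$ be the random graph that joins the two ends of each $\gamma\in\mathcal F$ with probability $1-e^{-s\Theta(\gamma)}$, independently of everything else.

LEMMA 6.1. *For every $\varepsilon>0$ and $\kappa$, there is $\tau=\tau(\varepsilon,\kappa,\rho,b)>0$ with the following property. Let $\mathcal F$ be $\kappa$-thin, let $L\subset V$ contain every $\gamma^+$, and let $\zeta$ be any fixed locally finite graph on $L$. Then, with all configurations restricted to $L$,*
$$\mathbf P[x\leftrightarrow\infty\text{ in }\eta\cup\xi_u\cup\zeta\cup\zeta_\tau]\le\mathbf P[x\leftrightarrow\infty\text{ in }\eta\cup\xi_{u+\varepsilon}\cup\zeta]$$
*for all $x\in L$ and $\varepsilon\le u<1-\varepsilon$.*

PROOF. Constants $C$ in this proof depend only on $\varepsilon,\kappa,\rho,b$. We first define a random flow on the chains. Put
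$$Z(v)=\sum_{\gamma:\,v\in\gamma^+}\frac{\Theta(\gamma)\mathbf 1_{\mathcal E_\gamma}}{\mathbf P[\mathcal E_\gamma]}.$$
Let $\hat\Theta(\gamma)=\Theta(\gamma)/\mathbf P[\mathcal E_\gamma]$ if $\mathcal E_\gamma$ occurs and $Z\le2\kappa c$ on $\gamma^+$. Otherwise let $\hat\Theta(\gamma)=0$. By (6.1), the conditional mean of $\sum_{v\in\gamma^+}Z(v)/c(v)$ given $\mathcal E_\gamma$ is at most $\kappa$. Markov's inequality and the definition of $\hat\Theta$ give
$$\mathbf E\,\hat\Theta(\gamma)\ge\frac{\Theta(\gamma)}2,\qquad\sum_{\gamma:\,v\in\gamma^+}\hat\Theta(\gamma)\le2\kappa c(v)\quad\text{for all }v.\tag{6.2}$$

Put $T=L\setminus B(x,n)$. Let $f(u,s)$ be the probability that $x\leftrightarrow T$ in $\eta\cup\xi_u\cup\zeta\cup\zeta_s$. It suffices to prove that $\partial_sf\le C\,\partial_uf$ for $u\ge\varepsilon$. We then take $\tau=\varepsilon/C$, integrate along the segment from $(u,\tau)$ to $(u+\varepsilon,0)$, and let $n\to\infty$.

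Let $A$ and $A'$ be the sets of vertices joined to $x$ and to $T$, respectively. All expectations below are restricted to the event $A\cap A'=\varnothing$. Russo's formula gives
$$\partial_sf=\mathbf E\sum_{\gamma\text{ with one end in each of }A,A'}\Theta(\gamma),\qquad\partial_uf\ge\mathbf E\,\#\{\text{edges of }G\text{ between }A\text{ and }A'\}.\tag{6.3}$$

Call $y$ an *entry* if there is an $\eta$-open path from $y$ to some $z$, inside the $R$-neighborhood of some $\gamma\in\mathcal F$, such that
$$d(y,A)\le\rho,\qquad d(z,A')\le\rho,\qquad\text{and either }y=z\text{ or }d(y,A)=\rho<d(z,A).$$

Condition on $A$ and $A'$. This involves only edges touching $A\cup A'$. So $\eta$ keeps its original law on the edges touching $\{v:d(v,A\cup A')\ge\rho\}$. Extend this part of $\eta$ to a configuration $\tilde\eta$ whose conditional law is the original law of $\eta$, and compute $\hat\Theta$ from $\tilde\eta$.

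Suppose that $\gamma$ has ends in $A$ and $A'$ and that $\hat\Theta(\gamma)>0$. Then the $R$-neighborhood of $\gamma$ contains an $\tilde\eta$-open path from $A$ to $A'$. Let $z$ be its first vertex within distance $\rho$ of $A'$. Let $y$ be its last vertex up to $z$ within distance $\rho$ of $A$. The segment from $y$ to $z$ is $\eta$-open, so $y\in\gamma^+$ is an entry. By (6.2) and (6.3),
$$\partial_sf\le4\kappa\,\mathbf E\sum_{y\text{ entry}}c(y).\tag{6.4}$$

Given an entry $y$, choose $z$ and $\gamma$ as in the definition. List the edges of a shortest path from $A$ to $y$, followed by those of a shortest path from $z$ to $A'$. Both paths lie in $\gamma^+$. Add these edges to $\xi_u$ one at a time, and stop just before $x$ becomes joined to $T$. Let $e'$ be the next edge on the list. In the modified configuration, $e'$ has one endpoint $v$ joined to $x$ and the other joined to $T$. Moreover, one of the following holds:

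(i) $e'$ lies in $B(y,\rho)$;

(ii) some open edge $e$ in $B(y,\rho)$ separates $x$ from $v$ in the open graph, and some open path that starts with $e$ and ends at $v$ has total $c$-weight at most $\kappa$.

Indeed, if (i) fails, then $y\ne z$ and the whole first path has been added. The second path avoids the original set $A$, because $d(z,A)>\rho$. So the first edge $e$ of the first path is the only open edge leaving that set. The route from $e$ through $y$ and $z$ to $v$ lies in $\gamma^+$, which gives (ii).

Now take any configuration in which $x\not\leftrightarrow T$ and $e'$ joins $A$ to $A'$. Let $Y(e')$ be the set of $y$ that satisfy (i) or (ii). The edges separating $x$ from $v$ appear in the same order on every simple open path from $x$ to $v$. Among those that occur in (ii), take the first. Its path to $v$ must contain all the others. Thus $Y(e')$ lies within distance $\rho$ of $e'$ or of a single path of $c$-weight at most $\kappa$. It follows that
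$$\sum_{y\in Y(e')}c(y)\le C.\tag{6.5}$$

For given $y$ and $e'$, the modification adds at most $2\rho$ edges, all within distance $\rho$ of $y$ or $e'$. Since $u\ge\varepsilon$,
$$\mathbf P[y\text{ is an entry leading to }e']\le C\,\mathbf P[x\not\leftrightarrow T,\ e'\text{ joins }A\text{ to }A',\ y\in Y(e')].$$
Multiply by $c(y)$ and sum over $y$ and $e'$. Then (6.3)–(6.5) give $\partial_sf\le C\,\partial_uf$. □

The next lemma supplies thin families whose ends are spread out over an arbitrarily sparse set.

LEMMA 6.2. *There is $\kappa$ with the following property. For all $\ell$ and $\sigma>0$, there is a finite union of levels $L$ such that, whenever $\Sigma\subset X_0$ comes within distance $\ell$ of every vertex of $X_0$, there is a $\kappa$-thin family of chains with ends in $\Sigma$ and with all $\gamma^+\subset L$. The total weight $J(s,s')$ of its chains from $s$ to $s'$ is symmetric and satisfies*
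$$1\le\sum_{s'}J(s,s')\le2,\qquad J(s,s')\le\sigma\qquad(s,s'\in\Sigma).$$

PROOF. Put $\nu=\beta/(4b)$, and let $k$ be a large integer, to be chosen in terms of $\ell$ and $\sigma$. For each $x_0\in X_0$, fix a shortest path from $\Sigma$ to $x_0$. Its length $i\le\ell$ is the *access length*.

An *arm* $\alpha$ consists of such a path followed by vertices $x_1,\dots,x_k$ with $Q(x_j,x_{j-1})>0$. The term $x_j$ has *depth* $j$, and the terms of the initial path have depth 0. Give the arm the mass
$$\mu(\alpha)=\nu^i\prod_{j=1}^ke^{-a}Q(x_j,x_{j-1}).$$
By (5.1), the arms starting at a given $s\in\Sigma$ have total mass between 1 and $\sum_i(b\nu)^i\le2$. The arms with $x_j=y$ have total mass
$$e^{-aj}\sum_{x_0\in X_0}Q^j(y,x_0)\,\nu^{d(x_0,\Sigma)}.\tag{6.6}$$
In particular, the total mass $\bar\mu(v)$ of the arms with a given last term $v$ is at least $\nu^\ell e^{-ak}$.

Our chains are the ordered pairs $(\alpha,\alpha')$ of arms with a common last term $v$, traversed down $\alpha$ and up $\alpha'$. Such a chain gets weight $\mu(\alpha)\mu(\alpha')/\bar\mu(v)$. Symmetry of $J$ and the bounds on its row sums are immediate. The arms from $s'$ to $v$ have mass at most $2e^{-ak}m_k$, so $J(s,s')\le4\nu^{-\ell}m_k$. By Lemma 5.1, this is at most $\sigma$ for large $k$. All sets $\gamma^+$ lie within distance $\ell+kD+R+\rho$ of $X_0$, which determines $L$.

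It remains to check (6.1), with $c(v)=2^{-d(v,\Sigma)/D}$. Below, $C$ does not depend on $\ell$, $k$ or $\Sigma$, while $C_\ell$ may depend on $\ell$. Fix a chain $\gamma$. The terms of an initial path are at distances $0,1,2,\dots$ from $\Sigma$, and $d(x_j,\Sigma)\ge ja/\lambda$. Hence
$$\#\{v\text{ near }\gamma:\ d(v,\Sigma)\le n\}\le C(n+1).\tag{6.7}$$
This gives the first inequality in (6.1).

Only chains $\gamma'=(\alpha,\alpha')$ with a term near $\gamma$ contribute to the second sum. Let $j$ be the largest depth of such a term. At the cost of a factor 2, assume that this term belongs to $\alpha$.

*Case 1: no term of $\alpha'$ is near $\gamma$.* Let $i$ be the access length of $\alpha$. There are at most $i+j+1$ near terms, all within distance $i+jD$ of $\Sigma$. So $\psi\le\beta^{-(i+j+1)}$, and the inner sum in (6.1) is at most $C(i+j+1)2^{i+j}$.

The arms of access length $i$ that have a given vertex as a term of depth $j$ have mass at most $(b\nu)^ie^{-aj}$. For $j\ge1$ this follows by restricting the sum in (6.6). For $j=0$ there are at most $b^i$ choices of $x_0$. Summing the weights over $\alpha'$ gives at most $\mu(\alpha)$. By (6.7), this case contributes at most
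$$C\sum_{i,j\ge0}(i+j+1)^2\Big(\frac{2b\nu}\beta\Big)^i\Big(\frac{2e^{-a}}\beta\Big)^j\le C.$$

*Case 2: some term of $\alpha'$ is near $\gamma$.* Now $\psi\le C_\ell\beta^{-2j}$, and the inner sum is at most $C_\ell(j+1)2^j$. The possible arms $\alpha$ have total mass at most $C_\ell(j+1)e^{-aj}$.

Fix $\alpha$, with last term $v$. By (6.7), there is a set of at most $C_\ell(j+1)$ vertices that must contain the term $x'_{j'}$ of $\alpha'$ for some $j'\le j$. A vertex $y$ of this set determines $j'$ by its height. The arms with $x'_{j'}=y$ and last term $v$ have mass at most
$$e^{-ak}Q^{k-j'}(v,y)\le e^{-ak}m_{k-j}\le\nu^{-\ell}m_{k-j}\,\bar\mu(v).$$
By (5.2), this case contributes at most
$$C_\ell\sum_{j=0}^k(j+1)^32^{-j}m_{k-j}.$$
This tends to 0 as $k\to\infty$, by Lemma 5.1 and dominated convergence. Choose $k$ so that it is at most 1. Then $\kappa$ does not depend on $\ell$, $\sigma$ or $\Sigma$. □

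We shall use the following case of Theorem 1.1 of Hartarsky, Severo and Teixeira [11].

(HST) *Let $\Lambda$ be a symmetric nonnegative weight on the pairs of a countably infinite set. Suppose that $\sum_{I\in W,\,I'\notin W}\Lambda(I,I')\ge5000\,|W|^{1/4}$ for every finite set $W$. If pairs are joined independently with probabilities $1-e^{-\Lambda}$, then every point lies in an infinite component with positive probability.*

THEOREM 6.3. *Suppose that $(G,\Gamma)$ is wide and $\eta$ meets the criterion. Then for every $\varepsilon>0$ there is a finite union of levels $L$ such that $(\eta\cup\xi_\varepsilon)\cap E(L)$ has an infinite cluster with positive probability.*

PROOF. We prove the statement with $4\varepsilon$ in place of $\varepsilon$, where $\varepsilon<1/4$. Take $\kappa$ from Lemma 6.2 and $\tau$ from Lemma 6.1. Fix an integer $N\ge10^4/\tau$, and put $S=2\tau N+1$. Choose $M$ so that
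$$\chi:=1-(1-\varepsilon^{Nr})^M\ge1/(1+e^{-S}).$$

*Cells and seeds.* Let $\ell_0=M(N+1)+1$. Take a maximal set of centers in $\mathcal H$ at mutual distances greater than $2\ell_0$. Partition $X_0$ into *cells* by assigning each vertex to a nearest center. Two cells are adjacent if an edge of $\mathcal H$ joins them. The cells have bounded size and a bounded number of neighbors. By (2.2), there is $\iota'>0$ such that every finite set $W$ of cells has at least $\iota'|W|^{1/2}$ adjacencies to its complement. Let $\ell\ge r$ bound the $G$-diameter of the union of two adjacent cells.

Along an $\mathcal H$-geodesic from each center, mark $M$ blocks of $N$ consecutive vertices, separated by single vertices. Join consecutive vertices of each block by shortest paths in $G$. This assigns at most $Nr$ edges to each block. Distinct blocks are disjoint and nonadjacent in $\mathcal H$, so their edge sets are disjoint.

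Take an independent Bernoulli($\varepsilon$) percolation $\xi'$. Using extra coins, declare blocks *active* independently with probability exactly $\varepsilon^{Nr}$, in such a way that the edges of every active block are in $\xi'$. A cell is *alive* if it has an active block. Its *seed* is a uniformly chosen active block if it is alive, and a uniformly chosen block otherwise. (Open seeds of this kind are used in [7].) By symmetry, given the positions of all seeds, the cells are alive independently with probability $\chi$. We condition on these positions, and let $\Sigma$ be the union of the seeds.

*Two families of chains.* For each ordered pair of adjacent cells, take a shortest path in $G$ between their seeds and give it weight 1. With $c\equiv1$, this family is $\kappa'$-thin for some $\kappa'$ that does not depend on the seeds. Let $\tau'$ be given by Lemma 6.1, and let $\zeta'_{\tau'}$ be the resulting random graph. Decrease $\tau'$ so that its product with the number of neighbors of any cell is at most 1.

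Choose $n_0$ with $\tau'\iota'n_0^{1/4}\ge5000$. Apply Lemma 6.2 with $\sigma=1/(2Nn_0)$. This gives a second family, its random graph $\zeta_\tau$, and a finite union of levels $L$. Enlarge $L$ to contain the $(\ell+R+\rho)$-neighborhood of $X_0$. It does not depend on the seeds.

For distinct cells $I,I'$, let $J(I,I')$ be the sum of $J$ over their seeds, and put
$$\Lambda(I,I')=\tau J(I,I')+\tau'\mathbf 1\{I,I'\text{ adjacent}\}.$$
The graph $\zeta_\tau\cup\zeta'_{\tau'}$ has an edge between the two seeds with probability $1-e^{-2\Lambda(I,I')}$, independently for different pairs. The weight $\Lambda$ has finite range, and its row sums are at most $S$.

A set $W$ of at most $n_0$ cells has boundary weight at least
$$\tau\big(N|W|-\sigma N^2|W|^2\big)\ge\tau N|W|/2\ge5000\,|W|.$$
A larger finite set has boundary weight at least $\tau'\iota'|W|^{1/2}\ge5000\,|W|^{1/4}$. So (HST) applies to $\Lambda$.

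*Dead cells.* We use a vertex-by-vertex comparison, as in McDiarmid [18]. Consider two directed models in which the cells choose their out-neighbors independently. In the first, $I$ chooses each $I'$ independently with probability $1-e^{-\Lambda(I,I')}$. In the second, a living cell uses the probabilities $1-e^{-2\Lambda(I,I')}$, and a dead cell chooses nothing. A set of total weight $s\le S$ is at least as likely to be hit in the second model, because
$$\chi(1-e^{-2s})\ge1-e^{-s}.$$

Consider the event that a directed path from a fixed cell leaves a fixed finite set. Given all choices except that of $I$, this event is either decided, or it asks the choice of $I$ to hit a certain set. So changing the cells from the first rule to the second, one at a time, cannot decrease its probability.

An exploration from one cell examines each pair at most once. Hence the reachable set in the first model has the law of the component in (HST). The living reachable cells in the second model have the law of a component of living cells joined by $\zeta_\tau\cup\zeta'_{\tau'}$. The seed of a living cell is connected in $\xi'$. We conclude that $\xi'\cup\zeta_\tau\cup\zeta'_{\tau'}$ has an infinite cluster in $L$ with positive probability.

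Finally, condition on $\xi'$ as well. Apply Lemma 6.1 with $u=\varepsilon$, conditionally on $\zeta'_{\tau'}$, to remove $\zeta_\tau$. Apply it again with $u=2\varepsilon$ to remove $\zeta'_{\tau'}$. Thus $\eta\cup\xi_{3\varepsilon}\cup\xi'$ has an infinite cluster in $L$ with positive probability. This percolation is dominated by $\eta\cup\xi_{4\varepsilon}$. □

**7. The critical points.** We first combine the results on heavy clusters in a form that does not refer to any particular model.

THEOREM 7.1. *Let $\eta_1\subset\eta_2\subset\cdots$ be jointly invariant percolations, each finitely dependent and positively associated. Suppose that their union $\omega$ has finite energy and has a heavy cluster with positive probability.*

(i) *If $(G,\Gamma)$ is not tree-like, then some $\eta_n$ has a heavy cluster with positive probability.*

(ii) *If $(G,\Gamma)$ is wide, then there is $n$ such that, for every $\varepsilon>0$, the percolation $\eta_n\cup\xi_\varepsilon$ has an infinite cluster in some finite union of levels with positive probability.*

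PROOF. We have $\sup_e\mathbf P[e\in\omega\setminus\eta_n]\to0$. So $\omega$ is mixing and positively associated. The number of its heavy clusters is almost surely constant, and by insertion tolerance it is 1 or $\infty$. If it is infinite, Theorem 4.1 gives both claims.

If it is 1, then positive association gives
$$\mathbf P[x\leftrightarrow y\text{ in }\omega]\ge\min_{v\in\mathcal O}\mathbf P[K_v\text{ is heavy}]^2=:2\beta>0$$
for all $x,y$. There are finitely many orbits of pairs at distance at most $D(\beta)$. So $\eta_n$ satisfies (5.3) when $n$ and $R$ are large. Apply Theorems 5.2 and 6.3. □

THEOREM 7.2. *Let $G$ be connected and locally finite, and let $\Gamma\le\mathrm{Aut}(G)$ be closed, quasi-transitive and nonunimodular. For every $q\ge1$, the free random-cluster model has the following properties.*

(i) *Almost surely there is no infinite cluster at $p_c$.*

(ii) *If $(G,\Gamma)$ is tree-like, then $p_h=1$. Otherwise $p_h<1$, and almost surely there is no heavy cluster at $p_h$.*

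(iii) *If $(G,\Gamma)$ is wide and $p\in(0,1)$, then $\phi_p$ has a heavy cluster if and only if $p>p_c(L)$ for some finite union of levels $L$. In particular, $p_h=\inf_Lp_c(L)$. If $(G,\Gamma)$ is not wide, then $p_c(L)=1$ for every such $L$.*

PROOF. (ii) Suppose that $(G,\Gamma)$ is tree-like and $p<1$. Let $C_j$ be the component of $x$ in $\{h\le h(x)+j\lambda\}$. It contains a vertex $y$ of height greater than $h(x)+(j-1)\lambda$. The inner endpoints of its boundary edges lie above $h(y)-\lambda$, in the component of $y$ in $\{h\le h(y)+\lambda\}$. By quasi-transitivity, their number is bounded uniformly in $j$. The edge boundaries of the $C_j$ are disjoint, so by (F2) one of them is closed almost surely. Then $K_x$ has a finite nonempty set of highest vertices, and it is light by Lemma 2.1.

Suppose that $(G,\Gamma)$ is not tree-like. For $p$ close to 1, Bernoulli($\bar p$) percolation meets the criterion for $\beta=1/2$. So $p_h<1$ by (F2) and Theorem 5.2. Also $p_h\ge p_c>0$ by (F2). If there were a heavy cluster at $p_h$, then Lemma 2.3 and Theorem 7.1(i) would give one at some $p_n<p_h$, which is impossible.

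(i) The graph $G$ is nonamenable (see [17]), so its Bernoulli critical probability is less than 1 [4]. By (F2), $0<p_c<1$. Since $p_c\le p_h$, part (ii) shows that there is no heavy cluster at $p_c$. Theorem 3.3 then excludes infinite clusters.

(iii) Let $(G,\Gamma)$ be wide, and suppose that $\phi_p$ has a heavy cluster. Apply Theorem 7.1(ii) to the percolations $\eta_n^E$ of Lemma 2.3. For the resulting $n$, choose $p'\in(p_n,p)$, and take the union of levels $L_0$ that corresponds to $\varepsilon=(p'-p_n)/q$. Let $L$ be a finite union of levels containing the $n$-neighborhood of $L_0$. By Lemma 2.3(d), $\eta_n^{E(L)}\cup\xi_\varepsilon$ percolates. By Lemmas 2.3(c) and 2.2, so does $\phi_{E(L),p'}$. Thus $p_c(L)<p$. The converse follows from (F1), since an infinite subset of $L$ is heavy.

If $(G,\Gamma)$ is not wide, then every component of $L$ has at most linear growth. Its Bernoulli critical probability is therefore 1, and (F2) gives $p_c(L)=1$. □

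COROLLARY 7.3. *On every nonamenable quasi-transitive graph, and for every $q\ge1$, the free random-cluster model has no infinite cluster at its critical point.*

PROOF. If $\mathrm{Aut}(G)$ is unimodular, this is proved in [9]. Otherwise, apply Theorem 7.2(i). □

REMARK 7.4. All the geometric cases occur. Let $T$ be a regular tree of degree at least 3, and let $\Gamma$ be the stabilizer of an end, multiplied by the translations of $\mathbb Z^d$ in the case of $T\times\mathbb Z^d$. Then $T$ is tree-like, $T\times\mathbb Z$ is neither tree-like nor wide, and $T\times\mathbb Z^d$ is wide for $d\ge2$.

REMARK 7.5. The free boundary condition cannot be dropped from Theorem 7.2(i). For $q>2$, the wired measure on a regular tree percolates at its critical point [8]. Our arguments approximate the measure from below, and they do not decide the wired case with $1<q\le2$.
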